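\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\title[The exact exponent of growth]{The exact exponent of growth in $\SL_n(\Z/p\Z)$ for large $n$}
\author{Claude}
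\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $n$ exceed an absolute constant and let $0<\epsilon<2/(n^2+n-2)$. We prove that every generating set $A$ of $\SL_n(\Z/p\Z)$ satisfies either $A\cdot A\cdot A=\SL_n(\Z/p\Z)$ or $|A\cdot A\cdot A|\geq C|A|^{1+\epsilon}$, where $C>0$ depends only on $n$ and $\epsilon$. The threshold $2/(n^2+n-2)$ is best possible.
\end{abstract}
\maketitle

Helfgott \cite{H2,H3} showed that a generating set $A$ of $\SL_2(\Z/p\Z)$ or $\SL_3(\Z/p\Z)$ satisfies $|A\cdot A\cdot A|\geq C|A|^{1+\epsilon}$ unless it is already very large. Gill and Helfgott \cite{GH} proved this in $\SL_n(\Z/p\Z)$ for $|A|<p^{n+1-\delta}$. Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS} removed the restriction on $|A|$ and treated all finite simple groups of Lie type.

These results leave open how large $\epsilon=\epsilon(n)$ can be. For $n=2$ there are explicit bounds in \cite{BR,Ko,RS}. For general $n$, the growth estimates of Bajpai, Dona and Helfgott \cite{BDH} give diameter $O_n((\log p)^{O(n^2)})$, which is what an exponent of order $1/n^2$ yields. Here we determine the exponent exactly for every large $n$.

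\begin{main}
There is an absolute constant $n_0$ with the following property. Let $G=\SL_n$ with $n\geq n_0$, and let
\[0<\epsilon<\frac{2}{n^2+n-2}.\]
Then there is $C>0$ such that, for every field $K=\Z/p\Z$ ($p$ prime) and every generating set $A$ of $G(K)$, either $A\cdot A\cdot A=G(K)$ or $|A\cdot A\cdot A|\geq C|A|^{1+\epsilon}$. For $\epsilon>2/(n^2+n-2)$ there is no such $C$.
\end{main}

The threshold is the reciprocal of the dimension of a Borel subgroup. We also show that, if only the small sets of \cite{GH} are allowed, the best exponent lies between $2/(n^2+n-2)$ and $2/(n^2-n)$ (Cor.~\ref{c:small}).

We pass to an ultraproduct of counterexamples, and attach to it a weighted flag of tangent spaces in $\fsl_n$. The growth of $A$ is at least the amount by which its elements move this flag, with no loss in the constant (\S\ref{s:tangent}). When $A^{-1}A$ is Zariski dense, this gives dimensional estimates whose error does not depend on $n$, and two pivoting arguments show that $A$ is very large (\S\ref{s:dense}). Otherwise we are left with a sharp inequality about flags, which we prove by studying vector fields on $\PP^{n-1}$ (\S\ref{s:flags}).

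\section{Notation and background}

Throughout, $G=\SL_n$, $\fg=\fsl_n$, $n$ is larger than a suitable absolute constant, and
\[d=n^2-1,\qquad \beta(j)=\frac{j(j+3)}2,\qquad b=\beta(n-1)=\frac{n^2+n-2}{2}.\]
Note that $d<2b$. Constants implied by $O(\cdot)$, $\ll$ and $\gg$ are \emph{absolute} unless a subscript says otherwise. In particular they do not depend on $n$.

\subsection{Arithmetic combinatorics}
We write $A_k$ for the set of products of $k$ elements of $A\cup A^{-1}\cup\{1\}$, and $X^j$ for a Cartesian power.

\begin{lem}\label{l:comb}
Let $K$ be a finite field and let $A\subset G(K)$ be non-empty.
\begin{enumerate}
\item If $|A\cdot A\cdot A|\leq R|A|$, then $|A_k|\leq (3R)^{O(k)}|A|$.
\item If $A$ meets exactly $r$ left cosets of a subgroup $H$, then $|A|\leq r|A_2\cap H|$ and $r|A_k\cap H|\leq|A_{k+1}|$.
\item If $|A|>2|G(K)|/|K|^{(n-1)/3}$, then $A\cdot A\cdot A=G(K)$.
\end{enumerate}
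\end{lem}

Part (1) follows from Ruzsa's inequalities \cite[\S3]{H4}, and (2) is elementary. Part (3) is Gowers's trick \cite{NP} combined with the Landazuri--Seitz bound \cite{LS}.

\subsection{Coarse dimension}
Let $K$ be a non-principal ultraproduct of a sequence of finite fields whose characteristics tend to infinity, and let $F$ be the ultraproduct of their algebraic closures. Then $F\cong\mathbb{C}$. All varieties are over $F$, and $\overline X$ denotes Zariski closure. An \emph{internal} set is an ultraproduct of sets. Fix an infinite non-standard real $N$. For internal $X$, let $\delta(X)$ be the standard part of $\log|X|/\log N$.

We use Hrushovski's formalism \cite{Hr}. There is an account in \cite[\S2.1]{BB}; the assumption on the characteristic made there plays no role in the facts below. Given finitely many internal sets, one can choose a countable language, extending that of rings, in which they are definable and in which
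\[\delta(x/c)=\inf\{\delta(X): x\in X,\ X\text{ definable over }c\}\]
has the following properties.
\begin{itemize}
\item $\delta(x,y/c)=\delta(x/c)+\delta(y/c,x)$.
\item A non-empty $c$-definable set $X$ contains an $x$ with $\delta(x/c)=\delta(X)$.
\item Given $x,c,c'$, some $x'$ with the same type as $x$ over $c$ has $\delta(x'/c,c')=\delta(x/c)$.
\end{itemize}
The structure is $\aleph_1$-saturated. The elements $x$ with $\delta(x/\emptyset)<\infty$ form an algebraically closed subfield of $F$, and \emph{tuple} will always mean a finite tuple from this subfield. If $X$ is definable without parameters and $\delta(X)<\infty$, then $\overline X$ is defined over a tuple. We write $\dim(x/c)$ for the transcendence degree of $\Q(c,x)$ over $\Q(c)$.

\subsection{Subspaces and Lie algebras}
For subspaces $E,E'\subset\fg$ and $g\in G$, write $gE$ for $\mathrm{Ad}(g)E$, and put
\[[E:E']=\dim E/(E\cap E'),\qquad \dist(E,E')=[E:E']+[E':E].\]
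A function $\nu$ on subspaces is \emph{submodular} if $\nu(E+E')+\nu(E\cap E')\leq\nu(E)+\nu(E')$. For fixed $L$, both $[L:E]$ and $\dist(L,E)$ are submodular in $E$. The next lemma is an easy case of a known principle on almost invariant subspaces; see \cite{KP}.

\begin{lem}\label{l:median}
Let $H$ be a connected closed subgroup of $G$. If $\dist(L',hL)\leq r$ for all $h\in H$, then $\dist(E,L)\leq r$ for some $H$-invariant subspace $E$.
\end{lem}
\begin{proof}
For each $E$, the maximum $\nu(E)=\max_h\dist(E,hL)$ is attained on a dense open subset of $H$. Hence $\nu$ is submodular, and so has a largest minimiser $E$. This subspace is $H$-invariant, and $\dist(E,L)=\nu(E)\leq\nu(L')\leq r$.
\end{proof}

\begin{lem}\label{l:prim}
Let $\fq$ be a finite-dimensional Lie algebra over $F$. Let $\fm$ be a maximal subalgebra of codimension $j$ containing no non-zero ideal of $\fq$. Then $\dim\fq\leq j^2+2j$, the radical of $\fq$ has dimension at most $j+1$, and a Levi subalgebra has rank at most $j$.
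\end{lem}
\begin{proof}
By Morozov's classification (see \cite[\S4]{Dr}), either $\fq=\fm\ltimes F^j$ with $\fm$ acting faithfully and irreducibly, or $\fq=\fs\oplus\fs$ with $\fs$ simple of dimension $j$, or $\fq$ is simple. The first two cases are clear.

In the third case $\fm$ is reductive or parabolic. If it is reductive, it acts faithfully on $\fq/\fm$, so $\dim\fq\leq j^2+j$. If it is parabolic, then $j$ is at least $r$, $2r-1$, $2r-1$, $2r-2$, $5$, $15$, $16$, $27$, $57$ in types $A_r$, $B_r$, $C_r$, $D_r$, $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ respectively, and the bound on $\dim\fq$ follows. The bound on the rank follows because a simple Lie algebra of rank $r$ has dimension between $r^2+2r$ and $4r^2$.
\end{proof}

In particular, a proper subalgebra of a simple Lie algebra of rank $r$ has codimension at least $r$. Also, if $j=1$ then $\fq$ is soluble or isomorphic to $\fsl_2$.

\section{Moving from sets to tangent spaces}\label{s:tangent}

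\subsection{Stable tuples}
Let $\lambda\geq0$. We say that $x$ is \emph{$\lambda$-stable} over $c$ if
\[\delta(x/c)-\delta(x/c')\geq\lambda\bigl(\dim(x/c)-\dim(x/c')\bigr)\]
for every tuple $c'\supset c$. By saturation, this depends only on the type of $(x,c)$.

\begin{lem}\label{l:stable}
Let $\lambda>0$ and let $x$ be $\lambda$-stable over $c$.
\begin{enumerate}
\item If $c'\supset c$ and $\delta(x/c')=\delta(x/c)$, then $\dim(x/c')=\dim(x/c)$ and $x$ is $\lambda$-stable over $c'$.
\item If $y$ is $\lambda$-stable over $c$ and $\delta(y/c,x)=\delta(y/c)$, then $(x,y)$ is $\lambda$-stable over $c$ and $\dim(x,y/c)=\dim(x/c)+\dim(y/c)$.
\item The image $z$ of $x$ under a polynomial map over $\Q(c)$ is $\lambda$-stable over $c$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate, and it gives the last assertion of (2). For the rest of (2), add the defining inequality for $x$ and $c'$ to that for $y$ and $(c',x)$.

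For (3), let $c'\supset c$. Replace $x$ by a tuple of the same type over $(c,z)$ with $\delta(x/c',z)=\delta(x/c,z)$. On passing from $c$ to $c'$, the value of $\delta$ now drops by the same amount for $z$ as for $x$, while $\dim$ drops by no more for $z$ than for $x$.
\end{proof}

\begin{lem}\label{l:chain}
Let $x\in G$ and $c$ be tuples and let $\eta>0$. There are tuples $c\subset c_1\subset\dots\subset c_l$ and reals $0=\lambda_0<\lambda_1<\dots<\lambda_l$ such that $x$ is $\lambda_i$-stable over $c_i$ and
\[\sum_i(\lambda_i-\lambda_{i-1})\dim(x/c_i)\geq\delta(x/c)-\eta.\]
\end{lem}
\begin{proof}
Let $\eta'=\eta/(d^2+d)$ and $c_1=c$, and write $t_i=\dim(x/c_i)$. While $t_i>0$, let $\mu_i\geq0$ be the largest number for which $x$ is $\mu_i$-stable over $c_i$. Choose $c_{i+1}\supset c_i$ with $t_{i+1}<t_i$ and
\[\delta(x/c_i)-\delta(x/c_{i+1})\leq\mu_i(t_i-t_{i+1})+\eta'.\]
Subtracting this from the stability inequality over $c_i$ shows that $\mu_{i+1}\geq\mu_i-\eta'$. After $l\leq d$ steps we reach $t_{l+1}=0$, and then $\delta(x/c_{l+1})=0$. Put $\lambda_i=\min_{k\geq i}\mu_k\geq\mu_i-d\eta'$. Then $\sum\lambda_i(t_i-t_{i+1})\geq\delta(x/c)-\eta$. Sum by parts, and discard the indices with $\lambda_i=\lambda_{i-1}$.
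\end{proof}

\subsection{A lower bound for products}
A \emph{tangent family} of a set $X\subset G$ is a closed irreducible subvariety $M$ of the product of $G$ with some Grassmannians of $\fg$, having the following two properties.
\begin{itemize}
\item Its points have the form $m=(x(m),L_1(m),\dots,L_l(m))$, with $x(m)\in G$ and $\fg\supset L_1(m)\supset\dots\supset L_l(m)$.
\item For each $i$ there is an irreducible variety $Z_i\subset\overline X$ such that every smooth point $z$ of $Z_i$ is $x(m)$ for some $m\in M$ with $L_i(m)=T_1(z^{-1}Z_i)$.
\end{itemize}
We put $R_i(m)=x(m)L_i(m)$; at the points just described this is $T_1(Z_iz^{-1})$. We write $t_i(M)=\dim L_i(m)=\dim Z_i$.

\begin{prop}\label{p:linear}
Let $\mathcal X$ be a finite collection of non-empty internal subsets of $G$ with $\delta<\infty$, and let $\eta>0$. There are weights $w_1,\dots,w_l>0$ and tangent families $M_X$ of the sets $X\in\mathcal X$ such that
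\[\sum_iw_it_i(M_X)\geq\delta(X)-\eta,\]
and such that, for all $X,Y,X'\in\mathcal X$, $a\in Y$, $m\in M_X$ and $m'\in M_{X'}$,
\begin{equation}\label{e:linear}
\sum_iw_i\dim\bigl(L_i(m)+aR_i(m')\bigr)\leq\delta(XaX').
\end{equation}
\end{prop}
\begin{proof}
Make the sets in $\mathcal X$ definable. For each $X$, take a tuple $c$ over which $\overline X$ is defined and a point $x\in X$ with $\delta(x/c)=\delta(X)$, and apply Lem.~\ref{l:chain}. We may repeat terms of a chain, and append terms containing $x$. So we may assume that the $\lambda_i$ are the same for all $X$. Put $w_i=\lambda_i-\lambda_{i-1}$.

Let $\xi=(x,c_l)$. Among tuples $e$ with $\delta(\xi/e)=\delta(\xi/\emptyset)$, choose one minimising $\dim(\xi/e)$. By additivity $\delta(x/e,c_i)=\delta(x/c_i)$. By Lem.~\ref{l:stable}(1), the locus $Z_i$ of $x$ over the algebraic closure of $\Q(e,c_i)$ therefore has dimension $\dim(x/c_i)$. The point
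\[m(\xi)=\bigl(x,T_1(x^{-1}Z_1),\dots,T_1(x^{-1}Z_l)\bigr)\]
is rational over $\Q(e,\xi)$. Let $M_X$ be its locus over the algebraic closure of $\Q(e)$. Since $x$ is generic in each $Z_i$ and Grassmannians are complete, $M_X$ is a tangent family. After adding algebraic elements to $e$, we may assume that $M_X$ is defined over $\Q(e)$.

It remains to prove \eqref{e:linear}. Use primes for the data attached to $X'$, and put $u=(e,e',a)$. Replace $\xi$ and $\xi'$ by tuples of the same types over $e$ and $e'$ respectively, so that
\[\delta(\xi/u)=\delta(\xi/\emptyset),\qquad\delta(\xi'/u,\xi)=\delta(\xi'/\emptyset).\]
By the choice of $e$ and $e'$, we have $\dim(\xi/u)=\dim(\xi/e)$ and $\dim(\xi'/u,\xi)=\dim(\xi'/e')$. So $(m,m')=(m(\xi),m(\xi'))$ is generic in $M_X\times M_{X'}$ over $\Q(u)$. By semicontinuity it suffices to treat this pair.

Let $u_i=(u,c_i,c_i')$ for $i\leq l$, and $u_{l+1}=(u,\xi,\xi')$. Additivity gives $\delta(x/u_i)=\delta(x/c_i)$ and $\delta(x'/u_i,x)=\delta(x'/c_i')$. By Lem.~\ref{l:stable}, the pair $(x,x')$ is generic in $Z_i\times Z_i'$ over $u_i$, and $z=xax'$ is $\lambda_i$-stable over $u_i$. Put $s_i=\dim(z/u_i)$, so that $s_{l+1}=0$. Then
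\[\delta(XaX')\geq\sum_{i\le l}\bigl(\delta(z/u_i)-\delta(z/u_{i+1})\bigr)\geq\sum_{i\le l}\lambda_i(s_i-s_{i+1})=\sum_{i\le l}w_is_i.\]
Finally, $s_i=\dim\overline{Z_iaZ_i'}$ is at least the rank of the derivative of the product map at $(x,x')$. That rank is $\dim(L_i(m)+aR_i(m'))$.
\end{proof}

\section{Dense sets that do not grow}\label{s:dense}

In this section $A\subset G(K)$ is an ultraproduct of generating sets such that
\begin{equation}\label{e:dense}
A_2\text{ is Zariski dense},\qquad d\leq\delta(A)\leq\delta(A\cdot A\cdot A)\leq d+O(1).
\end{equation}
Thus $\delta(A_k)\leq d+O(k)$ for standard $k$. Our aim is to show that $A\cdot A\cdot A=G(K)$.

\subsection{Intersections with varieties}
Estimates of the following kind go back to Larsen and Pink \cite{LP}, and are central to \cite{H3,BGT,PS}. What matters here is that the error does not depend on $n$.

\begin{lem}\label{l:LP}
For every variety $Z\subset G^j$ we have $\delta((A_k)^j\cap Z)\leq\dim Z+O(jk)$.
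\end{lem}
\begin{proof}
Let $j=1$, and suppose that $X=A_k\cap Z$ is non-empty. Apply Prop.~\ref{p:linear} to $\{A,A_2,X\}$ with $\eta=1$. Put $t_i=t_i(M_A)$ and $t_i'=t_i(M_X)\leq\dim Z$.

Fix $m\in M_A$. By density, some $a\in A_2$ maximises all the numbers $\dist(L_i(m),aR_i(m))$ over $a\in G$. Since $\fg$ is irreducible, Lem.~\ref{l:median} shows that these numbers are at least $\min(t_i,d-t_i)$. So \eqref{e:linear} gives
\[\sum w_i\bigl(t_i+\tfrac12\min(t_i,d-t_i)\bigr)\leq d+O(1),\quad\text{while}\quad\sum w_it_i\geq d-1.\]
Let $I=\{i:t_i\geq d/2\}$. It follows that $\sum_{i\in I}w_it_i\geq d-O(1)$ and $d\sum_{i\in I}w_i\leq d+O(1)$.

Applying \eqref{e:linear} to $A$ and $X$ gives $\sum w_i\max(t_i,t_i')\leq d+O(k)$. Hence $\sum_{i\notin I}w_it_i'=O(k)$, and $\delta(X)\leq1+\sum w_it_i'\leq\dim Z+O(k)$.

For $j>1$, project to the first factor, stratify the image by the dimension of the fibres, and use induction.
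\end{proof}

For a closed subgroup $H$, write $f(H)=\delta(A_2\cap H)$. Centralisers are taken in $G$.

\begin{cor}\label{c:cent}
For $a\in A_1$ we have $f(aHa^{-1})\geq f(H)-O(1)$. If $H$ is the centraliser of $j$ elements of $A_k$, then $f(H)\geq\dim H-O(jk)$.
\end{cor}
\begin{proof}
Use Lem.~\ref{l:comb}(2). For the first claim, note that $a(A_2\cap H)a^{-1}\subset A_4\cap aHa^{-1}$. For the second, the cosets of $H$ meeting $A$ correspond to the $A$-conjugates of the given $j$-tuple. These lie in $(A_{k+2})^j$ and in a variety of dimension $d-\dim H$.
\end{proof}

\subsection{Pivoting on tori}
The pivoting argument of \cite{H2,BGT,PS} needs regular elements in a given torus, and our error terms are too large to supply them. We show that the argument can be repaired unless elements of small rank appear.

\begin{lem}\label{l:tori}
There is $s=O(1)$ with the following property. Let $k\geq1$ be a possibly non-standard integer such that $A_{20k}$ has no element $x$ with $1\leq\rank(x-1)\leq s$. Then $\delta(A_k)\leq d+O(1)$.
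\end{lem}
\begin{proof}
Call a semisimple element $z$ \emph{almost regular} if it has at least $n-s$ simple eigenvalues. A commutator in $C(z)$ fixes the corresponding eigenvectors. So, by hypothesis,
\begin{equation}\label{e:comm}
\text{the elements of }A_{2k+2}\cap C(z)\text{ commute with each other.}
\end{equation}
In a maximal torus, the elements that are not almost regular lie in a variety of dimension at most $n-s/2$. Those in $A_2$ therefore form a set with $\delta\leq n-s/2+O(1)$. By Cor.~\ref{c:cent}, there is $c_1=O(1)$ with $f(C(z))\geq n-c_1$ for all $z\in A_2$.

Let $y\in A_2$ be regular semisimple and let $T=C(y)$. We claim that
\begin{equation}\label{e:rich}
|A_2\cap gTg^{-1}|\geq N^{n-c_1-1}\qquad(g\in A_k).
\end{equation}
The statement is internal, so we may use induction on the length of $g$. It holds for $g=1$. Suppose that it holds for $g'\in A_{k-1}$, and let $g=ag'$ with $a\in A_1$. Then $f(gTg^{-1})\geq n-O(1)$. If $s$ is a large enough constant, $A_2\cap gTg^{-1}$ thus contains an almost regular element $z$. By \eqref{e:comm}, $A_2\cap C(z)$ commutes with $gyg^{-1}$, and so lies in $gTg^{-1}$. This proves \eqref{e:rich}.

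By density, choose regular semisimple $y_1,y_2\in A_2$ whose tori $T_1,T_2$ have finite intersection. Each $g\in A_k$ gives at least $N^{2n-O(1)}$ pairs $(z_1,z_2)$ of almost regular elements $z_i\in A_2\cap gT_ig^{-1}$. All these pairs lie in one variety of dimension at most $d+2n$. If $g$ and $g'$ give the same pair, then $gT_ig^{-1}=g'T_ig'^{-1}$ by \eqref{e:comm}. So $g^{-1}g'$ lies in the finite group $N_G(T_1)\cap N_G(T_2)$. Lem.~\ref{l:LP} now gives $\delta(A_k)+2n-O(1)\leq d+2n+O(1)$.
\end{proof}

\subsection{Pivoting on splittings}
For a non-trivial splitting $F^n=U\oplus U'$, let $S(U,U')$ be the group of elements of $G$ that preserve $U$ and act on $U'$ as a scalar. Its dimension is $(\dim U)^2$.

\begin{lem}\label{l:swap}
There is $c_2=O(1)$ with the following property. Suppose that $u=\dim U$, $c\geq0$, $f(S(U,U'))\geq u^2-c$ and $u\geq2c+c_2$. Then the pairs of elements of $A_2\cap S(U,U')$ that act irreducibly on $U$ form a set with $\delta\geq2u^2-2c$, and
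\[f(S(U',U))\geq(n-u)^2-c_2.\]
\end{lem}
\begin{proof}
The pairs in $\GL_u$ with a common invariant subspace of dimension $v$ form a variety of codimension at least $v(u-v)$. So the reducible pairs in $S(U,U')$ lie in a variety of dimension at most $2u^2-u+1$, and Lem.~\ref{l:LP} gives the first claim. The centraliser of an irreducible pair is $S(U',U)$, so Cor.~\ref{c:cent} gives the second.
\end{proof}

\begin{lem}\label{l:start}
Let $x\in G(K)$ with $\rank(x-1)=t\geq1$, and let $3\leq j<n/t$. There are $j$ conjugates of $x$ by elements of $A_2$ whose common centraliser is $S(U',U)$, for a splitting defined over $K$ with $\dim U=jt$.
\end{lem}
\begin{proof}
Write $x-1=\sigma\tau$ with $\sigma:F^t\to F^n$ injective and $\tau:F^n\to F^t$ surjective. For $g_1,\dots,g_j\in G$, put $\sigma_i=g_i\sigma$, $\tau_i=\tau g_i^{-1}$ and $B_{ik}=\tau_i\sigma_k$. Consider the following open conditions: the block matrix $B=(B_{ik})$ is invertible; each $B_{1k}$ with $k>1$ is invertible; and only scalars commute with both $B_{12}B_{21}$ and $B_{13}B_{31}$.

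These conditions can be met. A generic block matrix with diagonal blocks $\tau\sigma$ satisfies them. Factoring it through $F^n$ gives injections $\sigma_i$ and surjections $\tau_i$ with $\tau_i\sigma_i=\tau\sigma$, and every such pair is $G$-conjugate to $(\sigma,\tau)$. By density, the conditions can thus be met with $g_i\in A_2$.

Then $F^n=U\oplus U'$, where $U=\bigoplus\operatorname{im}\sigma_i$ and $U'=\bigcap\ker\tau_i$. The group $S(U',U)$ commutes with every $\sigma_i\tau_i$. Conversely, let $h$ commute with them all. Then $h\sigma_i=\sigma_ih_i$ and $\tau_ih=h_i\tau_i$ for some $h_i\in\GL_t$, so $h_iB_{ik}=B_{ik}h_k$. Hence $h_1$ is scalar and every $h_k$ equals $h_1$. So $h\in S(U',U)$.
\end{proof}

\begin{prop}\label{p:dense}
If \eqref{e:dense} holds and $n$ is large, then $A\cdot A\cdot A=G(K)$.
\end{prop}
\begin{proof}
We have $\delta(K)\geq1$, since $\delta(A)\geq d$. By Lem.~\ref{l:comb}(3) it suffices to show that
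\begin{equation}\label{e:goal}
\delta(G(K))\leq d+n/4.
\end{equation}
As $G(K)$ contains transvections, there is a least $k\geq1$ such that $A_{20k}$ contains an element $x$ with $1\leq\rank(x-1)\leq s$. If $k\geq4$, replace $A$ by $A_{\lfloor(k-1)/3\rfloor}$. By Lem.~\ref{l:tori}, this preserves \eqref{e:dense}, with a larger absolute constant. In either case we now have $x\in A_{120}$.

Let $j$ be a large absolute constant, and let $n$ be large in terms of $j$. Take $(U,U')$ from Lem.~\ref{l:start} and put $u=\dim U$, so that $j\leq u\leq js$. Cor.~\ref{c:cent} gives $f(S(U',U))\geq(n-u)^2-O(j)$. Lem.~\ref{l:swap} then gives $f(S(U,U'))\geq u^2-c_2$. We claim that
\[|A_2\cap S(gU,gU')|\geq N^{u^2-c_2-1}\qquad(g\in G(K)).\]
If this holds for $g$, and $a\in A_1$, then $f(S(agU,agU'))\geq u^2-O(1)$, with a constant independent of $j$. Two applications of Lem.~\ref{l:swap} restore the bound $u^2-c_2$. The claim follows by internal induction.

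There are at least $|K|^{2u(n-u)}$ splittings $(gU,gU')$ with $g\in G(K)$. Each gives at least $N^{2u^2-O(1)}$ irreducible pairs as in Lem.~\ref{l:swap}, and such a pair determines the splitting. All these pairs lie in one variety of dimension at most $2u(n-u)+2u^2$. By Lem.~\ref{l:LP},
\[2u(n-u)(\delta(K)-1)\leq O(1),\]
again with a constant independent of $j$. So $\delta(G(K))=d\,\delta(K)\leq d+O(n/j)$, which gives \eqref{e:goal}.
\end{proof}

\section{A sharp bound on weighted flags}\label{s:flags}

This section is purely algebraic. View $\fg$ as a space of vector fields on $\PP=\PP^{n-1}$. Define the \emph{corank} of a subspace $E\subset\fg$ by
\[\cork E=n-1-\dim E\xi\qquad(\xi\in\PP\text{ generic}).\]
Corank is invariant under $G$ and under automorphisms of $F$. The function $-\cork$ is submodular, and only $E=0$ has corank $n-1$.

Call $E$ \emph{closed} if it is the intersection of $\fg$ with an $F(\PP)$-subspace of the rational vector fields. Equivalently, every larger subspace has smaller corank. Intersections of closed subspaces are closed, and every subspace lies in a unique closed subspace of the same corank.

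\subsection{Ideals}

\begin{prop}\label{p:ideals}
Let $H$ be a proper connected closed subgroup of $G$, with Lie algebra $\fh$, and let $\Sigma\subset G$ generate a Zariski-dense subgroup. There are $g\in\Sigma$, an integer $j\geq1$ and a subspace $E$ with $\cork E\geq j$ such that every ideal $\fl$ of $\fh$ satisfies
\begin{equation}\label{e:ideals}
[\fl:E]\leq\min(6j,\beta(j))\,[\fl:g\fl].
\end{equation}
\end{prop}
\begin{proof}
If $\cork\fh\geq1$, take $E=\fh$ and $j=1$. So suppose that $H$ has an open orbit $\Omega\subset\PP$. We first find $g\in\Sigma$ such that
\begin{equation}\label{e:intrans}
\text{every ideal of $\fh$ contained in $g\fh$ or in $g^{-1}\fh$ has positive corank.}
\end{equation}
If $\Omega\neq\PP$, choose $g$ with $g\Omega\neq\Omega$. An ideal of corank $0$ spans the tangent space at every point of $\Omega$. If it lay in $g^{\pm1}\fh$, we would have $\Omega\subset g^{\pm1}\Omega$. As $\PP$ is Noetherian, this would force $g\Omega=\Omega$. If $\Omega=\PP$, then $H$ is irreducible, hence semisimple, and $\PP$ is a product of flag varieties of its simple factors. So $\fh$ is simple, and any $g$ with $g\fh\neq\fh$ will do.

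Let $\fc$ be the largest ideal of $\fh$ contained in $g\fh$, and let $\fh_\xi$ be the stabiliser of a point $\xi\in\Omega$. By \eqref{e:intrans}, $\fc+\fh_\xi$ lies in a maximal subalgebra $\fm$ of $\fh$. Let $j$ be the codimension of $\fm$, and let $E\supset\fc$ be the largest ideal of $\fh$ in $\fm$. Then $\cork E\geq j$, and Lem.~\ref{l:prim} applies to $\fq=\fh/E$.

Let $\fl$ be an ideal of $\fh$, with image $\bar\fl$ in $\fq$. Put $\fk=\fl\cap g\fl$ and $r=[\fl:g\fl]$. Every $H$-invariant subspace of $\fk$ lies in $E$. In particular \eqref{e:ideals} holds if $r=0$, so let $r\geq1$.

The simple subalgebras of $\fl$ of rank greater than $r$ lie in $\fk$, and their span is $H$-invariant. So the simple factors of a Levi subalgebra of $\bar\fl$ have rank at most $r$, and
\[\dim\bar\fl\leq j+1+4rj\leq6jr.\]
If $r\geq2$, we also have $\dim\bar\fl\leq j^2+2j\leq\beta(j)r$.

Let $r=1$, and let $\fk_0$ be the largest ideal of $\fl$ in $\fk$. By Lem.~\ref{l:prim}, $\fl/\fk_0$ is soluble or isomorphic to $\fsl_2$. In the first case, a term of the derived series of $\fl$ lies in $\fk$. Then $\bar\fl$ is soluble, and $\dim\bar\fl\leq j+1\leq\beta(j)$. In the second case, $\fk_0$ is $H$-invariant, being one of finitely many ideals of $\fl$ with simple quotient. Then $\dim\bar\fl\leq3$, which is at most $\beta(j)$ if $j\geq2$.

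So we are done unless $j=1$, $\fq\cong\fsl_2$, and some ideal $\fl$ with $r=1$ maps onto $\fq$ with kernel $\fk_0$. Fix such an $\fl$. The image of $\fk$ in $\fq$ is a Borel subalgebra. Since $\fh\cap g\fh$ normalises $\fk$, it has the same image.

Now repeat the argument with $g^{-1}$ in place of $g$; this does not change the right side of \eqref{e:ideals}. We are done unless the same exception occurs. In that case, conjugating by $g$, we get an ideal $E'$ of $g\fh$ of positive corank with $g\fh/E'\cong\fsl_2$ and $[\fh\cap g\fh:E']=2$. Moreover, $E'$ contains every $g$-invariant ideal of $\fh$. So an ideal $\fa$ of $\fh$ lies in $E\cap E'$ if $g\fa=\fa$, and otherwise
\[[\fa:E\cap E']\leq[\fa:g\fa]+4\leq5[\fa:g\fa].\]
Since $\beta(2)=5$, it remains to show that $\cork(E\cap E')\geq2$.

Suppose not. Then $E$ and $E'$ have corank $1$ and lie in the same closed subspace $\tilde E$ of corank $1$. It is invariant under $H$ and $gHg^{-1}$, and contains neither $\fh$ nor $g\fh$. So $\tilde E\cap\fh=E$ and $\tilde E\cap g\fh=E'$, whence $\fk\cap E'=\fk\cap E=\fk_0$. Thus $g\fl\not\subset E'$. So $g\fl\cap E'$ has codimension $3$ in $g\fl$, and therefore equals $\fk_0$.

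Hence $\fl/\fk_0$ and $g\fl/\fk_0$ are two copies of $\fsl_2$ in $N_\fg(\fk_0)/\fk_0$ with a common Borel subalgebra. The third member of an $\fsl_2$-triple is determined by the other two, so the copies coincide. This contradicts $r=1$.
\end{proof}

\subsection{The bound}
Let $M$ be a tangent family, let $t_i=t_i(M)$, and let $w_i>0$ be weights. For $a\in G$, put
\[J_i(a)=\max_{m,m'\in M}[aR_i(m'):L_i(m)].\]
All these maxima are attained at a generic pair $(m,m')$.

\begin{prop}\label{p:flags}
Let $n$ be large and $t_1\leq d-2$. Let $\Sigma\ni1$ be a countable set generating a Zariski-dense subgroup of $G$. If $\sum w_iJ_i(a)\leq\kappa$ for all $a\in\Sigma$, then $\sum w_it_i\leq b\kappa$.
\end{prop}

The proof occupies the rest of the section. Suppose that $J_i(a)\geq2$ for all $a\in\Sigma$. Deleting the index $i$ then lets us lower $\kappa$ by $2w_i$, and lowers $\sum w_it_i$ by at most $2bw_i$. So we may assume that
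\begin{equation}\label{e:cheap}
\text{for each $i$ there is $a\in\Sigma$ with $J_i(a)\leq1$.}
\end{equation}
We may also assume that some index remains, that $\kappa>0$ and, by scaling, that $\kappa=1$.

Call $i$ \emph{rigid} if $L_i$ and $R_i$ are both constant on $M$. If $i$ is not rigid, then $J_i(a)\geq1$ for every $a$. So the total weight $w$ of the non-rigid indices is at most $1$.

\begin{lem}\label{l:group}
There are a proper connected closed subgroup $H$ and ideals $\fl_i$ of $\fh$ such that $\dist(\fl_i,L_i(m))=O(1)$ for all $i$ and $m$, and $\fl_i=L_i(m)$ for rigid $i$.
\end{lem}
\begin{proof}
Let $Z=Z_1$, and put $\Lambda_z=T_1(z^{-1}Z)$ for smooth $z\in Z$. We claim that the $\Lambda_z$ either contain a common subspace of codimension at most $2$, or lie in a common space of dimension $t_1+1$.

If $R_1$ is constant, then $Z$ is a coset of a subgroup and $\Lambda_z$ is constant. Otherwise \eqref{e:cheap} gives distinct spaces $Y,Y'$ of dimension $t_1$ with $[\Lambda_z:Y]\leq1$ and $[\Lambda_z:Y']\leq1$ for all $z$. If $[Y:Y']=2$, every $\Lambda_z$ contains $Y\cap Y'$. If $[Y:Y']=1$, each $\Lambda_z$ contains $Y\cap Y'$ or lies in $Y+Y'$. Since $Z$ is irreducible, one of these alternatives holds for all $z$. This proves the claim.

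In the first case, let $H$ be the identity component of $\{h:Zh=Z\}$. Its Lie algebra is $\bigcap_z\Lambda_z$.

Otherwise the $\Lambda_z$ are hyperplanes in a space $\fs$, and three of them are kernels of independent linear forms. The Maurer--Cartan form $\theta=z^{-1}dz$ on $Z$ takes values in $\fs$, and hence so does $d\theta=-\frac12[\theta,\theta]$. Thus $[\Lambda_z,\Lambda_z]\subset\fs$. The exterior squares of the three hyperplanes span $\bigwedge^2\fs$, so $\fs$ is a subalgebra. The smooth locus of $Z$ then lies in a left coset of the corresponding connected analytic subgroup. As $\Lambda_z$ is not constant, $\dim\overline{Z^{-1}Z}>t_1$. So $Z^{-1}Z$ contains an open subset of that analytic subgroup, and $H=\overline{Z^{-1}Z}$ is an algebraic group with Lie algebra $\fs$.

In both cases $H\subset\overline{Z^{-1}Z}$, $\dist(\fh,\Lambda_z)\leq2$ and $\dim H\leq t_1+1<d$. Also $\fh$ contains $L_i$ for every rigid $i$.

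By \eqref{e:cheap}, any two values of $L_i$ on $M$ are at distance at most $4$, and the same holds for $R_i$. If $h=x(m_1)^{-1}x(m_2)$, then
\[\dist(L_i(m_1),hL_i(m_2))=\dist(R_i(m_1),R_i(m_2)).\]
So $\dist(L_i(m),hL_i(m))\leq12$ for all $h\in H$, and this distance is $0$ for rigid $i$. For non-rigid $i$, let $\fl_i$ be the intersection of $\fh$ with the subspace given by Lem.~\ref{l:median}.
\end{proof}

\subsection{A convex polygon}
Let $F_0\subset F$ be a countable algebraically closed field over which $M$ and the elements of $\Sigma$ are defined. Fix a point $(m,m')$ of $M\times M$ generic over $F_0$, and write $L_i=L_i(m)$, $R_i=R_i(m')$. Call a subspace \emph{constant} if it is defined over $F_0$. A subspace defined over both $F_0(m)$ and $F_0(m')$ is constant.

We use a polygon of Harder--Narasimhan type (compare \cite{Gr}). The function
\[\nu(E)=\sum_iw_i[L_i:E]\]
is submodular. Let $\phi$ be the largest convex function on $[0,n-1]$ with $\phi(\cork E)\leq\nu(E)$ for all $E$. It is non-decreasing, with $\phi(0)=0$ and $\phi(n-1)=\sum w_it_i$. For $1\leq j\leq n-2$, put
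\[\gamma_j=\phi(j+1)-2\phi(j)+\phi(j-1),\qquad e_j=1-\gamma_j.\]

Suppose that $\gamma_j>0$. The subspaces of corank $j$ with $\nu=\phi(j)$ are then the minimisers of the submodular function $\nu-\sigma\cork$, for a suitable $\sigma>0$. So there is a largest one, $E_j$, and it is closed. We have
\begin{gather}
\cork E=j\ \text{ and }\ \nu(E)<\phi(j)+\gamma_j\quad\Longrightarrow\quad E\subset E_j,\label{e:near}\\
k>j\ \text{ and }\ \gamma_k>0\quad\Longrightarrow\quad E_k\subset E_j.\label{e:nest}
\end{gather}
Indeed, suppose that $E\not\subset E_j$ has corank $k\geq j$. Then $E+E_j$ has corank $j-t$ for some $t\geq1$, and $E\cap E_j$ has corank at least $k+t$. So $\nu(E)\geq\phi(j-t)+\phi(k+t)-\phi(j)\geq\phi(k)+\gamma_j$.

The flag $(R_i)$ is obtained from $(L_i)$ by a field automorphism followed by a conjugation. So it has the same polygon $\phi$; let $E_j'$ be its corresponding subspaces. Then $E_j$ is defined over $F_0(m)$, and $E_j'$ over $F_0(m')$.

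\begin{lem}\label{l:gaps}
We have $e_j\geq0$ for all $j$, and $\sum_{n/4\leq j\leq3n/4}e_j\gg wn$.
\end{lem}
\begin{proof}
Suppose that $\gamma_j>0$. Since $1\in\Sigma$ and $\fg$ is irreducible, there is $a\in\Sigma$ with $aE_j'\neq E_j$; fix one such $a$ for each $j$. Put $E=E_j$, $E'=aE_j'$, $Q=E\cap E'$ and $L_i'=aR_i$. Let $\nu'$ be defined from $(L_i')$ as $\nu$ is from $(L_i)$. For a subspace $P\supset E+E'$, put
\[\Delta_i=[L_i':L_i]+[L_i:E]+[L_i':E']-[L_i:P]-[L_i':Q].\]

We claim that $\Delta_i\geq0$. Drop the index $i$, and write $\tilde X$ for the image of $X\cap P$ in $P/Q$. As $\tilde E\cap\tilde E'=0$,
\begin{align*}
[L':Q]-[L':E']&=\dim(\tilde L'\cap\tilde E'),\\
[L:E]-[L:P]&=[\tilde L:\tilde E]\geq\dim(\tilde L\cap\tilde E').
\end{align*}
Hence $\Delta\geq[L':L]-[\tilde L':\tilde L]=[L':L]-[L'\cap P:L+Q]\geq0$. Moreover, $\Delta=0$ implies
\begin{equation}\label{e:exact}
L+L'=L+(L'\cap P),\qquad(L+L')\cap(L+Q)=L.
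\end{equation}

Take $P=E+E'$ and sum over $i$ with weights $w_i$. This gives
\begin{equation}\label{e:sum}
\nu(E+E')+\nu'(Q)\leq2\phi(j)+1=\phi(j-1)+\phi(j+1)+e_j.
\end{equation}
Here $\cork(E+E')=j-t$ for some $t\geq1$, and $\cork Q\geq j+t$. So $t\gamma_j\leq1$. This proves the first assertion, which is trivial when $\gamma_j=0$.

Call $j\in[n/3,2n/3]$ \emph{good} if $e_{j-1},e_j,e_{j+1}<1/3$, and let $j$ be good. Then $t=1$. By \eqref{e:sum},
\[\nu(E+E')<\phi(j-1)+\gamma_{j-1},\qquad\nu'(Q)<\phi(j+1)+\gamma_{j+1}\leq\phi(j+2).\]
So $\cork Q=j+1$, and \eqref{e:near} gives $E+E'\subset E_{j-1}$ and $Q\subset aE'_{j+1}$. The same holds with the two flags exchanged. The spaces $Q$, $E_{j\pm1}$ and $aE'_{j\pm1}$ are closed, so
\[E_{j-1}=aE'_{j-1},\qquad Q=E_{j+1}=aE'_{j+1}.\]
In particular these spaces are constant.

Now take $P=E_{j-1}$, and let $\Delta_i'$ be $\Delta_i$ with the two flags exchanged. Then
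\begin{equation}\label{e:defect}
\sum_iw_i(\Delta_i+\Delta_i')\leq2e_j.
\end{equation}
Say that $i$ is \emph{exact} at $j$ if $\Delta_i=\Delta_i'=0$. In that case \eqref{e:exact} and its mirror image give $L_i+P=L_i'+P$ and $L_i\cap Q=L_i'\cap Q$. So
\[L_i+E_{j-1},\qquad R_i+E'_{j-1},\qquad L_i\cap E_{j+1},\qquad R_i\cap E'_{j+1}\]
are constant.

Suppose that $i$ is exact at three good indices $j_1,j,j_2$ with $j_1+2\leq j\leq j_2-2$. Use the notation above for $j$. By \eqref{e:nest}, exactness at $j_1$ makes $L\cap P$ and $L'\cap P$ constant, and exactness at $j_2$ makes $L+Q$ and $L'+Q$ constant. By exactness at $j$,
\[L+L'=L+(L'\cap P)=L'+(L\cap P).\]
This space is defined over both $F_0(m)$ and $F_0(m')$, so it is constant. The second equation of \eqref{e:exact} and its mirror image now show that $L$ and $L'$ are constant. Thus $i$ is rigid.

So a non-rigid index is exact at no more than four good indices. If there are $r$ good indices, \eqref{e:defect} gives $2\sum_{j\text{ good}}e_j\geq w(r-4)$. This suffices if $r\geq n/6$. Otherwise there are $\gg n$ indices $j\in[n/4,3n/4]$ with $e_j\geq1/3$, which suffices because $w\leq1$.
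\end{proof}

\begin{proof}[Proof of Prop.~\ref{p:flags}]
Take $H$ and $\fl_i$ from Lem.~\ref{l:group}. The elements $a\,x(m')$ with $a\in\Sigma$ generate a dense subgroup. Apply Prop.~\ref{p:ideals} to them, obtaining $g=a\,x(m')$, $j$ and $E$. Since $gL_i(m')=aR_i$, we have $\sum w_i[\fl_i:g\fl_i]\leq1+O(w)$. Therefore
\begin{equation}\label{e:first}
\phi(j)\leq\nu(E)\leq\sum w_i[\fl_i:E]+O(w)\leq\min(6j,\beta(j))+O(jw).
\end{equation}

Let $\psi(k)=\phi(k)-\beta(k)$ for integers $0\leq k\leq n-1$. We must show that $\psi(n-1)\leq0$. We have $\psi(0)=0$, and the second differences of $\psi$ are $-e_k\leq0$.

If $j>n/4$, then \eqref{e:first} gives $\phi(j)=O(j)$. So $\psi(j)\leq0$ for large $n$, and concavity gives $\psi(n-1)\leq0$.

If $j\leq n/4$, then $\psi(j)-\psi(j-1)\leq\psi(j)/j\leq O(w)$. Hence
\begin{align*}
\psi(n-1)&=\psi(j)+(n-1-j)\bigl(\psi(j)-\psi(j-1)\bigr)-\sum_{k=j}^{n-2}(n-1-k)e_k\\
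&\leq O(wn)-cwn^2
\end{align*}
for an absolute $c>0$, by Lem.~\ref{l:gaps}. This is at most $0$ for large $n$.
\end{proof}

\section{Generating sets grow at the sharp rate}

\begin{proof}[Proof of the Main Theorem]
Let $\epsilon<1/b$, and suppose that no constant $C$ works. Then there are generating sets $A^{(s)}\subset G(\Z/p_s\Z)$ whose triple products are proper subsets of size less than $|A^{(s)}|^{1+\epsilon}/s$. In particular $|A^{(s)}|$ and $p_s$ tend to infinity. Let $A$ be the ultraproduct, and take $N=|A|^{1/d}$. Then
\[\delta(A)=d,\qquad\delta(A\cdot A\cdot A)\leq d+\epsilon d<d+2.\]

By Prop.~\ref{p:dense}, $A_2$ is not Zariski dense. It follows that $\dim\overline A\leq d-2$. Indeed, if $Z\subset\overline A$ were an irreducible hypersurface, then $\overline{Z^{-1}Z}\subset\overline{A_2}$ would also be one. So $Z$ would be a coset of a subgroup of codimension $1$, and $G$ has no such subgroup.

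Let $\Sigma\ni1$ be a countable Zariski-dense subset of $A\cup\{1\}$. A closed subgroup containing $\Sigma$ is internal and contains $A$, so it contains the dense subgroup $G(K)$. Thus $\Sigma$ generates a dense subgroup.

Apply Prop.~\ref{p:linear} to $\{A,A\cup\{1\}\}$ and let $M=M_A$. Then $t_1\leq d-2$ and $\sum w_it_i\geq d-\eta$. For $a\in\Sigma$,
\[\sum w_i\bigl(t_i+J_i(a)\bigr)\leq\delta(AaA)\leq d+\epsilon d.\]
So Prop.~\ref{p:flags} applies with $\kappa=\epsilon d+\eta$, and gives $d-\eta\leq b(\epsilon d+\eta)$. Since $b\epsilon<1$, this is false for small $\eta$.

For sharpness we use a subgroup together with a few more elements, in the spirit of the examples in \cite{PS,BR}. Let $B$ be the group of upper triangular matrices in $G(\Z/p\Z)$. Let $s_i$ be a signed permutation matrix of determinant $1$ representing the transposition $(i\ i+1)$. Then $A=B\cup\{s_1,\dots,s_{n-1}\}$ generates. The set $A\cdot A\cdot A$ is the union of the double cosets $Bs_iB$, each of size $p|B|$, and of $O_n(1)$ sets of size at most $|B|$. As $|B|=p^{n(n-1)/2}(p-1)^{n-1}$, we get $|A\cdot A\cdot A|\ll_n|A|^{1+1/b}$. Also $A\cdot A\cdot A\neq G(\Z/p\Z)$ for large $p$.
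\end{proof}

\begin{cor}\label{c:small}
Let $n$ be large and $0<\theta\leq n+1$. Let $\epsilon^*$ be the supremum of the $\epsilon$ for which $|A\cdot A\cdot A|\gg_{n,\theta,\epsilon}|A|^{1+\epsilon}$ holds for all primes $p$ and all generating sets $A\subset G(\Z/p\Z)$ with $|A|<p^\theta$. Then
\[\frac2{n^2+n-2}\leq\epsilon^*\leq\frac2{n^2-n}.\]
\end{cor}
\begin{proof}
Such sets are too small to satisfy $A\cdot A\cdot A=G(\Z/p\Z)$, so the lower bound follows from the Main Theorem.

For the upper bound, let $R$ be a large integer, let $p$ be large in terms of $R$, $n$ and $\theta$, and let $\zeta$ be a primitive root modulo $p$. Let $h_i$ be the diagonal matrix with $i$th entry $\zeta^{n-1}$ and all other diagonal entries $\zeta^{-1}$. Put
\[D=\{h_2^{k_2}\cdots h_n^{k_n}:|k_i|\leq R^{i-1}\}.\]
Then $|D|\geq R^{n(n-1)/2}$ and $|D\cdot D\cdot D|\ll_n|D|$. Let $v$ be the elementary transvection with a $1$ in position $(1,2)$. The set $A=D\cup\{v,s_1,\dots,s_{n-1}\}$ generates, and $|A|<p^\theta$.

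For each $g\in A\setminus D$, the set $D$ is covered by $O(R)$ translates of a subset $D'$ with $g^{-1}D'g\subset D$. For $g=v$ or $g=s_1$, define $D'$ by $k_2=0$. For $g=s_i$ with $i\geq2$, define it by $|k_{i+1}|\leq R^{i-1}$. Hence $|DgD|\ll_nR|D|$, and so $|A\cdot A\cdot A|\ll_nR|A|\leq|A|^{1+2/(n^2-n)}$.
\end{proof}

\section{Generalisations}

The proof uses the fields $\Z/p\Z$ only through the fact that their ultraproduct has characteristic $0$. So the growth bound in the Main Theorem holds, with the same proof, over all finite fields whose characteristic exceeds a constant depending on $n$ and $\epsilon$. Fields of fixed characteristic are not covered, since the arguments with tangent spaces and Lie algebras in \S\ref{s:flags} need characteristic $0$.

Three further questions are left open. The first is whether $1/b$ is the right exponent for small $n$; we use that $n$ is large in Prop.~\ref{p:dense} and in Prop.~\ref{p:flags}, and we have not computed $n_0$. The second is whether the endpoint $\epsilon=1/b$ is admissible; coarse dimension cannot detect factors $|A|^{o(1)}$, and our proof gives no value for $C$. The third is the exact value of $\epsilon^*$ in Cor.~\ref{c:small}, where the two bounds differ by the factor $1+2/n$.

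\end{document}
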